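\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\msl}{\mathscr L}\newcommand{\RN}{\mathrm N}\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\cyc}{\mathrm{cyc}}\newcommand{\an}{\mathrm{an}}\newcommand{\sm}{\mathrm{sm}}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
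\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Dist}{Dist}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\newcommand{\s}{\medskip\noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{On the Birch and Swinnerton-Dyer Conjecture for CM Elliptic Curves over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and Main Theorems}

Let $E$ be an elliptic curve over a number field $F$, and let $\Sha(E/F)(p)$ be the $p$-primary part of its Tate--Shafarevich group. When $E(F)$ has rank one and $L(s,E/F)$ has a simple zero at $s=1$, the conjecture of Birch and Swinnerton-Dyer predicts that the order of $\Sha(E/F)$ is
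$$\Sha_\an(E/F)=\frac{L'(1,E/F)}{\Omega(E/F)\,R_\infty(E/F)}.$$
Here $\Omega(E/F)$ includes the Tamagawa numbers and $R_\infty(E/F)$ includes the torsion; see the notations below.

\begin{thm}\label{main}
Let $F$ be any totally real field, and $E$ an elliptic curve over $F$ with complex multiplication over $\ov F$ by an order in $K$. Let $p$ be any prime of potentially good ordinary reduction, that is, any prime split in $K$.
\begin{enumerate}
\item[(i)] If $\ord_{s=1}L(s,E/F)=1$, then $E(F)$ has rank one, $\Sha(E/F)(p)$ is finite, and $\Sha_\an(E/F)$ is an algebraic number such that, at every place of $\ov\BQ$ above $p$,
$$\ord_p\Sha_\an(E/F)=\ord_p|\Sha(E/F)(p)|.$$
\item[(ii)] Conversely, rank one and finiteness of $\Sha(E/F)(p)$ imply $\ord_{s=1}L(s,E/F)=1$.
\end{enumerate}
\end{thm}

\s{\em Remark.} The main assertion is the formula in (i). The prime $p$ may be $2$, may ramify in $F$, may be bad for $E$, and may divide class numbers or the order of the torsion. The curve need not be a quotient of the Jacobian of a Shimura curve over $F$.

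For $F=\BQ$ and odd $p$ this is the theorem of Li, Liu and Tian \cite{LLT}, which extends work of Perrin-Riou \cite{PR} and Rubin \cite{Ru}; see \cite{LTYZ} for $p=2$. Over $\BQ$, the full formula in analytic rank at most one has now been announced for all elliptic curves \cite{OA}. We make no use of that announcement. Over other fields the closest results are the following two. Disegni \cite[Theorem D]{D1}, \cite{D2}, using a divisibility of Hsieh \cite{Hs}, proved the inequality $\le$ in (i) for good primes $p$ that do not divide $6$, the discriminant of $F$, or the relative class number of $FK$. Castella \cite{Ca} proved a rank one formula at split $p>3$ for curves whose torsion points generate an abelian extension of $K$.

We do not treat primes that are inert or ramified in $K$, so the full formula over $F$ is not obtained here.

\medskip
Since bad primes are allowed, the theorem applies uniformly in families of twists.

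\begin{thm}\label{twists}
Every CM elliptic curve over a totally real field $F$ has infinitely many quadratic twists of rank one for which the $p$-part of the BSD formula holds at all $p$ split in $K$. For example, this holds for infinitely many curves $y^2=x^3-d^2x$ over $F$ and all $p\equiv1\bmod 4$.
\end{thm}
\begin{proof}
Twisting by a quadratic character $\eta$ that is trivial at the bad finite places multiplies the root number by $\prod_{v|\infty}\eta_v(-1)$. So either sign can be forced by local conditions. By \cite[Theorem B]{FH}, infinitely many twists have analytic rank zero and infinitely many have analytic rank one. Apply Theorem \ref{main} to the latter.
\end{proof}

The proof of Theorem \ref{main} follows the strategy of \cite{PR,LLT}. Put $M=FK$. The ingredients are these.
\begin{enumerate}
\item A two variable main conjecture over $M$. Rubin's theorem concerns abelian extensions of $K$, and Hsieh's gives one divisibility under hypotheses on $p$, so we prove the case we need in \S\S2--3. We use a refined $p$-adic class number formula for all finite extensions of $K$, in the spirit of Colmez's residue formula \cite{Co}. Unique factorization of polynomials then separates the individual characters. The tools are the classes of Kings and Sprang \cite{KS}, the cocycles of Spiess and Dasgupta \cite{Sp,DS}, and Kolyvagin primes as in \cite{MR}, taken along an ultrafilter as in \cite{Sw}.
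\item A cyclotomic descent, with an exact computation of the local terms at $p$ (\S4). As in \cite{LLT}, the tame case rests on Stickelberger's theorem.
\item The Gross--Zagier formulae of \cite{YZZ} and \cite{D2}, and Bertrand's theorem \cite{Be} (\S5). Following \cite{BDP,BD}, we take Heegner points for the field $M$ itself, on an auxiliary CM abelian variety.
\end{enumerate}

\s{\bf Notations.} Fix $K\subset\ov\BQ\subset\BC$ and an arbitrary isomorphism $\BC\cong\BC_p$. Write $p\CO_K=\fp\fp^*$, with $\fp$ induced by this isomorphism, and write $a\sim b$ if $a/b$ is a $p$-adic unit. Fix a character $\psi$ of $\BQ_p$ with kernel $\BZ_p$. Let $E_0/\ov\BQ$ be the curve $\BC/\CO_K$, and choose $\Omega$ so that $\Omega\,dz$ generates the differentials of a good model of $E_0$ at $p$. Let $\BD$ be the ring of integers of a finite extension of $\wh{\BQ}_p^{\rm ur}$ over which this model is defined. We enlarge $\BD$ when needed to contain values of characters. Fix the isomorphism $\wh E_0\cong\wh{\mathbb G}_m$ over $\BD$ that induces $\psi^{-1}$ on $E_0[\fp^\infty]=\BQ_p/\BZ_p$.

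Reciprocity maps send uniformizers to arithmetic Frobenius elements, and we write $\rho_v$ for the local components of a Galois character $\rho$. For $L/K$ finite, put $\RN=\RN_{L/K}$ and $L_\fp=L\otimes_KK_\fp$, with ring of integers $\CO_\fp$. A character $\rho:G_L\to\BC_p^\times$ has \emph{type} $(k,0)$ if $\rho_\fp^\sm:=\rho_\fp\RN^k$ and all $\rho_v$ with $v\nmid\fp$ are locally constant. These are then the components of a Hecke character, also written $\rho$. Put
$$\gamma(\rho)=\prod_{w|\fp}\gamma(1,\rho^\sm_w,\psi\circ\Tr),\qquad \gamma(s,\beta,\cdot)=\epsilon(s,\beta,\cdot)\frac{L(1-s,\beta^{-1})}{L(s,\beta)},$$
with self-dual measures. A superscript on an $L$-function lists omitted Euler factors.

For $E$ over a number field $F$, with an invariant differential $\omega$ and local N\'eron differentials $\omega_v$, put
$$\Omega(E/F)=|d_F|^{-1/2}\prod_{v|\infty}\int_{E(F_v)}|\omega|_v\cdot\prod_{v\nmid\infty}c_v|\omega/\omega_v|_v,$$
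using twice the Lebesgue measure at complex places. Let $(\ ,\ )_\infty$ be the N\'eron--Tate pairing over $F$, and $(\ ,\ )_p$ the canonical $p$-adic height pairing for $\log\chi_\cyc$. For $*\in\{\infty,p\}$ and a maximal independent set of points $P_i$, put $R_*(E/F)=\det\big((P_i,P_j)_*\big)/[E(F):\sum\BZ P_i]^2$.

\section{Katz's $p$-adic L-function and its Derivatives}

Let $L/K$ be any finite extension, of degree $n$. Put $U=1+p^2\CO_\fp$, which $p^{-2}\log$ identifies with $\CO_\fp\cong\BZ_p^n$. Call a finite set $S$ of primes of $L$ \emph{large} if it contains all primes above $\fp^*$, contains none above $\fp$, and generates the ray class group modulo $\fp^2$. Let $\Gamma=\Gamma_S$ be the group of $S$-units lying in $U$. It is free of rank $n-1+|S|$. Put $L_S=\prod_{v\in S}L_v$ and $\CO_S=\prod_{v\in S}\CO_v$. Let $\CG_S$ be the Galois group of the maximal abelian extension of $L$ unramified outside $S$ and $\fp$. For large $S$ it is the quotient of $L_S^\times\times U$ by the closure of $\Gamma$.

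\begin{thm}\label{measure}
For large $S$ there is $\theta_S\in\BD[[\CG_S]]$ such that, for $k\in\{1,3\}$ and all $\rho$ of type $(k,0)$,
$$\theta_S(\rho)=u_k\,\Omega^{-kn}\,\gamma(\rho)\,L^{(S\fp)}(0,\rho^{-1}).$$
The constants $u_k\neq0$ do not depend on $S$ or $\rho$, and $u_1$ is a unit.
\end{thm}

Such measures are due to Katz \cite{Ka}, Colmez--Schneps \cite{CS} and Kings--Sprang \cite{KS}. We construct them in a way that also yields the following derivatives.

\begin{thm}\label{deriv}
Let $B$ be a $\BD/p^m$-algebra and $\rho:\CG_S\to B^\times$ a locally constant character. Let $W\subsetneq S$ be such that $\rho_v=1$ for $v\in W$, and let $a=(a_v)_{v\in W}$ be continuous homomorphisms $L_v^\times\to\BZ/p^m$. There are elements $\theta_S(\rho;a)\in B$, multilinear in $a$, compatible with change of $B$ and $m$, and equal to $\theta_S(\rho)$ for $W=\emptyset$, with the following properties.
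\begin{enumerate}
\item[(a)] For $v\notin S$, $v\nmid\fp$, we have $\theta_{S\cup v}(\rho;a)=(1-\rho(v)^{-1})\theta_S(\rho;a)$. If $\rho_v=1$, then $\theta_{S\cup v}(\rho;a,\ord_v)=\theta_S(\rho;a)$.
\item[(b)] Let $W\sqcup W'\subsetneq S$, with $\rho_v=1$ also for $v\in W'$. Let $b:\CG_S\to\BZ/p^{m'}$ satisfy $b_v=0$ for $v\in W$, where $m'$ is so large that $(1+T)^b$ is defined in $B[T]/(T^{|W'|+1})$. In this ring,
$$\theta_S(\rho(1+T)^b;a)=T^{|W'|}\,\theta_S(\rho;a,(b_v)_{v\in W'}).$$
\item[(c)] If $W=S\setminus\{v_0\}$, then $\theta_S(1;a)=u\Reg_S(a)$. Here $u$ is a unit independent of $a$, and $\Reg_S(a)$ is the determinant of
$$(p^{-2}\log,a):\ \Gamma\otimes\BZ/p^m\longrightarrow\CO_\fp/p^m\oplus(\BZ/p^m)^W.$$
\end{enumerate}
\end{thm}

We first construct a cohomology class of $\Gamma$. For a fractional ideal $\fa$ supported on $S$, let $A_\fa=\fa\otimes_{\CO_K}E_0$. This is an abelian scheme over $\BD$ with complex points $(L\otimes_K\BC)/\fa$. Inclusions of ideals give \'etale isogenies, and $g\in\Gamma$ gives an isomorphism $A_\fa\cong A_{g\fa}$. The elements of $L_S/\fa\CO_S$ are disjoint sections of $A_\fa$. All $A_\fa$ have the same formal group $\CO_\fp\otimes\wh{\mathbb G}_m$. We identify its character group, by the trace, with the inverse different $X\subset L_\fp$, on which $g$ acts as $g^{-1}$. Fix an $\CO_\fp$-generator $x_0$ of $X$, and put $Y=x_0U=x_0+p^2X$.

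Now work over $R=\BD/p^m$. The group scheme $A_\fa[\fp^j]$ is diagonalizable with character group $X/p^jX$, and has only one point. Translation by it therefore grades the Zariski sheaves $\CO_{A_\fa}$ and $\Omega^n_{A_\fa}$ by $X/p^jX$. Thus locally constant functions $X\to R$ act on these sheaves. The completed local ring at the origin is the ring $R[[X]]$ of measures on $X$. Functions act on it by multiplication, and evaluation at the origin is the total mass.

Put $\CF=1_Y\CO_{A_\fa}$. This is the line bundle on $A_\fa/A_\fa[\fp^2]$ attached to the character $x_0$. On the special fibre it is a non-trivial element of $\mathrm{Pic}^0$, so
\begin{equation}\label{vanish}
\RG(A_\fa,\CF)=0.
\end{equation}
Let $\omega_X$ be the invariant $n$-form given by a basis of $X$, and put $\CN(x)=\RN(x/x_0)$. The map $f\mapsto(\CN f)\omega_X$ is a $\Gamma$-equivariant isomorphism $\CF\cong1_Y\Omega^n_{A_\fa}$. Let $\delta_0\in H^n_{\{0\}}(\Omega^n_{A_\fa})$ be the class of the zero section, and let $\delta\in H^n_{\{0\}}(\CF)$ correspond to $1_Y\delta_0$.

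The Cousin complex of $\CF$, with terms $\bigoplus_{\mathrm{codim}\,y=i}H^i_y(\CF)$ for $0\le i\le n$, computes $\RG(A_\fa,\CF)$, and so is exact. Traces along the \'etale isogenies are surjective on its terms. Hence the inverse limit over $\fa$ is an exact complex $\CC$ of $\Gamma$-modules, and $\delta\in(\CC^n)^\Gamma$. Let $\CC_0$ be the corresponding Cousin complex on $\mathrm{Spec}\,R[[X]]$. It is a resolution of $R[[Y]]$.

Write $\Dist(Z,-)=\Hom(C_c^\infty(Z,\BZ),-)$, an exact functor. Completing at the sections $L_S/\fa\CO_S$ and translating to the origin gives an equivariant map $\CC\to\Dist(L_S,\CC_0)$. It sends $\delta$ to the Dirac distribution at $0$ with value $\delta$. Since $\CC$ is exact, $\delta$ is the coboundary of an element of the total complex $C^\bullet(\Gamma,\CC)$, unique up to a coboundary. On $L_S\setminus0$ this element becomes a cocycle. It defines a canonical class
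$$\xi\in H^{n-1}\big(\Gamma,\Dist(L_S\setminus0,R[[Y]])\big).$$
By construction, its boundary $\partial\xi$ for the sequence
$$0\to R[[Y]]\to\Dist(L_S,R[[Y]])\to\Dist(L_S\setminus0,R[[Y]])\to0$$
is the class of $\delta$ in $H^n(\Gamma,\CC_0)=H^n(\Gamma,R[[Y]])$.

\begin{lem}\label{residue}
The total mass of $\partial\xi$, as an alternating form on $\Gamma$, is $(g_1,\dots,g_n)\mapsto u\det(p^{-2}\log g_i)$ with $u\in R^\times$.
\end{lem}
\begin{proof}
The abstract group $U$ acts on $\CC_0$ and fixes $\delta$. So the form extends to $U/U^{p^m}\cong(\BZ/p^m)^n$, and is a multiple of the determinant. It remains to show that it is non-zero on a basis $g_1,\dots,g_n$ of $U$, after replacing $R$ by its residue field $k$. Note that $\delta$ stays non-zero, since the residue of $[-x_0]\cdot1_Y\delta_0$ is $1$.

We have $k[[Y]]=[x_0]Q$, where $Q=k[[p^2X]]=k[[s_1,\dots,s_n]]$ and $s_i=[(g_i^{-1}-1)x_0]-1$. Let $\fm$ be the maximal ideal of $Q$. Then $g_is_j\equiv s_j\bmod\fm^4$, and
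$$(g_i-1)([x_0]f)=[x_0]\big(s_if+(1+s_i)(g_if-f)\big).$$
So $g_i-1$ raises the $\fm$-adic filtration by one and acts as $s_i$ on the graded ring. In particular, the total mass identifies $H^n(\BZ^n,k[[Y]])=k[[Y]]/\sum(g_i-1)k[[Y]]$ with $k$.

Blow up $\fm$ and complete along the exceptional divisor $\mathbb P^{n-1}$, with ideal $I$. The $g_i$ act trivially on the underlying space. Again $g_i-1$ maps $[x_0]I^j$ to $[x_0]I^{j+1}$ for all $j\in\BZ$, and acts as $s_i$ on the graded pieces. The Koszul complex of the $s_i$ is exact on each standard chart and on each intersection of charts. By successive approximation, so is the Koszul complex of the $g_i-1$ on the sections of $\bigcup_j[x_0]I^j$. By the theorem on formal functions, the \v Cech complex of this sheaf computes the cohomology of $[x_0]Q$ on the punctured spectrum. That complex therefore has no $\BZ^n$-cohomology. It is the cone of $\CC_0^n[-n]\to\CC_0$, so $H^0(\BZ^n,\CC_0^n)\to H^n(\BZ^n,k[[Y]])=k$ is an isomorphism. Hence the image of $\delta$ is non-zero.
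\end{proof}

\begin{proof}[Proof of Theorem \ref{deriv}]
We use the cocycles of \cite{Sp,DS}. Let $g\in L_v^\times$ act on functions by $(gf)(y)=\rho_v(g)f(g^{-1}y)$. Put $\phi_v=\rho_v1_{\CO_v}$ for $v\in S\setminus W$, and $\phi_v=a_v1_{\CO_v}$ for $v\in W$. Let $z_v(g)=(1-g)\phi_v$. In the first case this cocycle has values in $C_c^\infty(L_v^\times,B)$. In the second it has values in $C_c^\infty(L_v,B)$, and $z_v(g)(0)=a_v(g)$. Since $W\ne S$ and $\rho_S\rho_\fp$ is trivial on $\Gamma$, we may define
$$\theta_S(\rho;a)=\Big\langle\xi\cup\Big(\bigcup_{v\in S}z_v\Big)\otimes\rho_\fp^{-1}|_Y,\ [\Gamma]\Big\rangle .$$
The fundamental class $[\Gamma]$ is oriented by a fixed orientation of $\Gamma_1=\Gamma\cap\CO_L^\times$ and the ordering of $S$, so that the Shapiro isomorphisms below carry no sign. For $W=\emptyset$ and varying $B,m$, this defines the measure $\theta_S$.

(a) As $S$ is large, $\ord_v$ identifies $\Gamma_{S\cup v}/\Gamma_S$ with $\BZ$. In both cases $z_v$ is inflated from $\BZ$ and has values in the free $B[\BZ]$-module generated by $1_{\CO_v}$. Its value at a uniformizer $\varpi$ is $1_{\CO_v}-1_{\varpi\CO_v}$, respectively $1_{\varpi\CO_v}$. So its class in $H^1(\BZ,B[\BZ])=B$ is $1-\rho(v)^{-1}$, respectively $1$. By uniqueness, the class $\xi$ for $S\cup v$, restricted to $\Gamma_S$ and evaluated on $1_{\CO_v}$, is the class for $S$. Now apply Shapiro's lemma.

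(b) For $v\in W'$, subtract from $z_v$ the coboundary of $1_{\CO_v}\in C_c^\infty(L_v)$. This replaces $\phi_v$ by $((1+T)^{b_v}-1)1_{\CO_v}\equiv Tb_v1_{\CO_v}\bmod T^2$.

(c) The cocycle $\bigcup_{v\in S}z_v$ is, up to sign, the coboundary of the $C_c^\infty(L_S)$-valued cochain $\bigcup_{v\in W}z_v\otimes1_{\CO_{v_0}}$. The value of this cochain at $0$ is $\bigcup_{v\in W}a_v$. So $\theta_S(1;a)$ is, up to sign, the total mass of $\langle\partial\xi\cup\bigcup_va_v,[\Gamma]\rangle$. Apply Lemma \ref{residue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
We use the following case of the computation in \cite[\S3]{KS}. Let $z_1,\dots,z_n$ be the coordinates on $L\otimes_K\BC$ given by the embeddings. Let $y\ne0$ be a torsion point of $A_\fa(\BC)$, and $d>1$ an integer congruent to $1$ modulo its order. Let $\Gamma'\subset\Gamma_1$ have finite index and fix $y$. The Eisenstein--Kronecker class $\mathrm{EK}\in H^{n-1}_{\Gamma'}(A_{\fa,\BC}\setminus A_\fa[d],\Omega^n)$ has residue $d^{2n}(0)-A_\fa[d]$. Applying $(\partial_{z_1}\cdots\partial_{z_n})^{k-1}$, restricting to $y$ and pairing with $[\Gamma']$ gives, with a universal sign,
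\begin{equation}\label{EK}
\pm(k-1)!^n\,(d^{2n}-d^{kn})\sum_{\lambda\in(y+\fa)/\Gamma'}\RN(\lambda)^{-k}|\RN(\lambda)|^{-2s}\Big|_{s=0}\ dz_1\wedge\dots\wedge dz_n .
\end{equation}

Let $0\ne y\in L_S/\fa\CO_S$. By construction, $\CN\xi(1_{y+\fa\CO_S})\,\omega_X$, restricted to $\Gamma'$, is the expansion at $y$ of the unique class
$$\xi_\fa\in H^{n-1}_{\Gamma'}(A_\fa\setminus A_\fa[\fp^2],1_Y\Omega^n)$$
with residue $1_Y\delta_0$. The vanishing \eqref{vanish} also holds over $\BD$ and over $\BC$, on the quotient by $A_\fa[\fp^2]$. So $\xi_\fa$ exists over $\BD$ and commutes with base change. Over $\BC$, for $d\equiv1\bmod p^2$, uniqueness gives $1_Y\mathrm{EK}=d^{2n}\xi_\fa-[d]^*\xi_\fa$. At points fixed by $d$, the derivative of the right side is $d^{2n}-d^{kn}$ times that of $\xi_\fa$. This factor is non-zero and cancels against the one in \eqref{EK}.

By Shapiro's lemma,
$$\theta_S(\rho)=\sum_{\fb\in\BZ^S/\Gamma}\big\langle\xi(\rho_S1_\fb\otimes\rho_\fp^{-1}),[\Gamma_1]\big\rangle,$$
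where $1_\fb$ is the indicator function of the elements of $L_S^\times$ with valuations $\fb$. On $Y$ we have $\rho_\fp^{-1}=\RN(x_0)^k\CN^kh$, where $h=1_Y(\rho_\fp^\sm)^{-1}$. The function $\CN$ acts as a non-zero multiple of $\partial_{z_1}\cdots\partial_{z_n}$. The function $h$ acts as the sum over $t\in L_\fp/\CO_\fp$ of $\wh h(t)$ times translation by $t$, where $\wh h(t)=\int_Xh(x)\psi(\Tr xt)\,dx$ and $\vol X=1$. So \eqref{EK} gives
$$\theta_S(\rho)=c_k\sum_{\lambda\in L^\times/\Gamma}\rho_S(\lambda)\,\wh h(\lambda)\,\RN(\lambda)^{-k},\qquad c_k\neq0,$$
where $\lambda$ is integral outside $S$ and $\fp$, and the sum is regularized as in \eqref{EK}. Put $D=[X:\CO_\fp]$. Then
$$c_1=\pm\RN(x_0)\frac{dz_1\wedge\dots\wedge dz_n}{\omega_X}\sim D^{-1}\cdot D^{1/2}\Omega^{-n}.$$
Since $S$ is large, $L^\times/\Gamma$ is the product of $L_\fp^\times/U$ and the group of ideals prime to $S\fp$. Hence the sum is $L^{(S\fp)}(0,\rho^{-1})$ times $\sum_{t\in L_\fp^\times/U}\wh h(t)\rho_\fp^\sm(t)^{-1}$. Our $dx$ is $D^{-1/2}$ times the self-dual measure, and $|x_0|=D$. By Tate's local functional equation, the last sum is $D^{1/2}\gamma(\rho)$.
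\end{proof}

\section{The Two Variable Main Conjecture}

Keep $L$ and a large set $S$. Let $K_\infty$ be the $\BZ_p^2$-extension of $K$, and $\Lambda=\BD[[\Gal(K_\infty/K)]]$. A \emph{branch} is a character $\rho:\CG_S\to\Lambda^\times$ of the form $g\mapsto\chi_0(g)[g]$, with $\chi_0$ of finite order. Each branch specializes to a character of type $(3,0)$, whose $L$-value is an absolutely convergent Euler product. So $\theta_S(\rho)\ne0$.

Let $G_{L,S\fp}$ be the Galois group of the maximal extension unramified outside $S$ and $\fp$. For a character $\rho$ of $\CG_S$, put
$$\cD_S(\rho)=\mathrm{Cone}\Big(\RG(G_{L,S\fp},\rho^{-1}\chi_\cyc)\to\bigoplus_{w|\fp}\RG(L_w,\rho^{-1}\chi_\cyc)\Big)[-1].$$
We form it over a compact ring containing the values of $\rho$, and extend scalars. As $L$ is totally imaginary, this complex is perfect, also for $p=2$. By Poitou--Tate duality \cite[Chapter 6]{Ne}, its dual, shifted by $-3$, is
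$$\cD_S^\vee(\rho)=\mathrm{Cone}\Big(\RG(G_{L,S\fp},\rho)\to\bigoplus_{v\in S}\RG(L_v,\rho)\Big)[-1].$$
Neither complex has residual $H^0$, and their Euler characteristics vanish. So $\cD_S(\rho)$ is represented by a square matrix in degrees $1,2$. Let $f_S(\rho)$ be its determinant. It is defined up to a unit and commutes with specialization.

\begin{thm}\label{imc}
If the branch $\rho$ specializes to a $\BZ_p^\times$-valued character, then $\theta_S(\rho)\Lambda=f_S(\rho)\Lambda$.
\end{thm}

Both sides obey the same formal rules. The localization triangle gives $f_{S\cup v}(\rho)=(1-\rho(v)^{-1})f_S(\rho)$. Next, suppose $\sum m_j\Ind_{L_j}^L\chi_j=0$, with $\chi_j$ of finite order, everything unramified outside $S\fp$, and the primes above $S$ large for each $L_j$. Then
\begin{equation}\label{artin}
\prod_j\theta_{L_j,S}(\chi_j\rho)^{m_j}\quad\text{and}\quad\prod_jf_{L_j,S}(\chi_j\rho)^{m_j}\quad\text{are units},
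\end{equation}
where negative powers are to be moved to the other side. For $\theta$ this holds for every character $\rho$ of $\CG_S$, with a constant unit independent of $S$. Indeed it suffices to check characters of type $(1,0)$, and $\gamma$-factors are inductive up to constant roots of unity. For $f$ it holds on branches, by Shapiro's lemma. The choice of lattice in an Artin representation does not matter there: by Tate's formulae, a finite module killed by the uniformizer gives a complex of Euler characteristic zero over the reduction of $\Lambda$.

\s{\bf Auxiliary primes.} Fix a non-principal ultrafilter on the positive integers $i$. Limits and the words ``almost all'' refer to it. Replace $\BD$ by the inverse limit of the ultrapowers of the rings $\BD/p^m$. This is a complete discrete valuation ring with the same uniformizer, and Theorem \ref{imc} can be checked after this faithfully flat extension.

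Let $H/L$ be finite abelian with group $G$, unramified outside $S\fp$, and put $H_\infty=HK_\infty(\mu_{p^\infty})$. An \emph{auxiliary prime} for $H/L$ is a sequence $\ell=(\ell_i)$ of primes of $L$ whose Frobenius elements tend to $1$ in $\Gal(H_\infty/L)$. Sequences that agree for almost all $i$ are identified, and we usually omit the index $i$. For each $m$ and almost all $i$, the group $\Hom(L_\ell^\times,\BZ/p^m)$ has a basis $t_\ell,\ord_\ell$, where $t_\ell$ extends a discrete logarithm on the residue field.

Let $V$ be a finite set of auxiliary primes, and put $a_\ell=x_\ell t_\ell+y_\ell\ord_\ell$ with variables $x_\ell,y_\ell$. We use the same $a_\ell$ at all primes of $H$ above $\ell$. For a character $\rho$ of $\Gal(H_\infty/L)$ with values in $\Lambda$ or $\BD[[T]]$, define the multilinear form
$$\theta_V(\rho;a)=\lim_i\theta_{S\cup V}(\rho;a),$$
the limit being taken modulo each power of the maximal ideal.

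Let $\kappa:\Gal(K_\infty/K)\to\BZ_p$ be surjective and unramified outside $\fp$. For every prime $v\nmid\fp$, the component $\kappa_v$ is a non-zero multiple of $\ord_v$. For $\chi\in\wh G$ write $\chi_T=\chi(1+T)^\kappa$.

\begin{lem}\label{kummer}
There is an integer $j$, depending only on $L$, such that for every finite set $S'$ of primes not above $\fp$, the image of the Kummer map $G_{L^\ab}\to\Hom(\Gamma_{S'},\BZ_p(1))$ contains $p^j\Hom(\Gamma_{S'},\BZ_p(1))$.
\end{lem}
\begin{proof}
The kernel of $\Gamma_{S'}/p^m\to L^\times/p^m$ is killed by $[\CO_\fp^\times:U]$. The kernel of $L^\times/p^m\to(L^\ab)^\times/p^m$ is $H^1(L^\ab/L,\mu_{p^m})$, which is killed by every $\chi_\cyc(g)-1$. Now use Kummer duality.
\end{proof}

So if $g\in G_L$ fixes $\mu_{p^\infty}$, we can modify $g^{p^j}$ by an element of $G_{L^\ab}$ to give it any Kummer character divisible by $p^j$. Recall that the Kummer character of a Frobenius element at $\ell$ is $t_\ell$, for a suitable choice of discrete logarithm.

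\begin{lem}\label{product}
Let $L\subset L_1\subset H$, and assume the primes above $S$ are large for $L_1$. Let $V_1$ be the set of primes of $L_1$ above $V$. For every character $\chi_1$ of $\Gal(H/L_1)$,
$$\theta_{V_1}(\chi_{1,T};a)=u\prod_{\chi\in\wh G,\ \chi|_{L_1}=\chi_1}\theta_V(\chi_T;a),\qquad u\in\BD^\times.$$
\end{lem}
\begin{proof}
It suffices to treat values $x_\ell,y_\ell\in p^j\BZ_p$. Choose $g\in G_L$ fixing $H(\mu_{p^\infty})$, with $\kappa(g)\ne0$. Fix $m'$. By Lemma \ref{kummer} and Chebotarev's theorem, there are primes $q=q_i$ whose Frobenius elements tend to $g^{p^j}$ on $H_\infty$, and such that $t_q=-\sum_{\ell\in V}a_\ell$ on $\Gamma_{S\cup V}$ modulo $p^{m'}$. The homomorphism $t_q+\sum a_\ell$ on $\CO_q^\times\times L_{S\cup V}^\times\times U$ kills $\Gamma_{S\cup V}$. So it defines $b:\CG_{S\cup V\cup q}\to\BZ/p^{m'}$ with $b_\ell=a_\ell$ for $\ell\in V$.

Apply \eqref{artin} to the set $S\cup V\cup q$ and the characters $\chi_T(1+T')^b$. Compare coefficients of $T'^{|V_1|}$, using Theorem \ref{deriv}(b) and then (a). Letting $m'$ grow, we get the asserted identity with both sides multiplied by $(1-(1+T)^{-p^j\kappa(g)})^{[L_1:L]}$, which is non-zero.
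\end{proof}

We next define regulators. Let $V_H$ be the set of primes of $H$ above $V$, and let $H_\fp^0$ be the kernel of the trace $H_\fp\to\BQ_p$. For $\ell\in V$ choose $\lambda|\ell$, and choose $\varpi_\lambda\in H^\times\otimes\BQ$ with divisor $\lambda$ and with denominator dividing the class number. The space of $V_H$-units, tensored with $\BQ_p$, is
$$\mathcal E_V=(\CO_H^\times\otimes\BQ_p)\oplus\bigoplus_{\ell\in V}\BQ_p[G]\varpi_\lambda.$$
Since $\kappa(\mathrm{Frob}_\lambda)\to0$, we have $\Tr\log\varpi_\lambda\to0$. In the limit we get a $G$-equivariant map
$$(\log,a):\mathcal E_V\longrightarrow H_\fp^0\oplus\BQ_p^{V_H}$$
between isomorphic $G$-modules. Let $R_V(\chi;a)$ be its determinant on the $\chi$-eigenspaces. Here we use fixed bases for the units and for $H_\fp^0$, together with the projections of $\varpi_\lambda$ and $\lambda$. Thus $R_{V\cup\ell}(\chi;a,\ord_\ell)=R_V(\chi;a)$.

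Suppose that the set $S_H$ of primes above $S$ is large, and fix $v_0\in S_H$. Then
\begin{equation}\label{regprod}
\lim_i\Reg_{S_H\cup V_H}\big((\kappa_v)_{v\in S_H\setminus v_0},a\big)=C\prod_{\chi\in\wh G}R_V(\chi;a),\qquad C\ne0.
\end{equation}
Indeed, by global reciprocity, $\Tr\log$ is in the limit a non-zero multiple of $\sum_{v\in S_H}\kappa_v$. So one logarithmic row may be replaced by $\kappa_{v_0}$. The rows $\kappa_v$ are non-zero multiples of $\ord_v$, and the matrix becomes block triangular.

A multilinear form in $a$ is determined by the polynomial in the $y_\ell$ obtained by putting all $x_\ell=1$. Call $V$ \emph{good} if the polynomials so obtained from the $R_V(\chi;a)$, $\chi\in\wh G$, are absolutely irreducible, pairwise non-proportional, and all involve one common variable.

\begin{lem}\label{good}
Every $V$ is contained in a good set.
\end{lem}
\begin{proof}
Adding an auxiliary prime $\ell'$, with $\lambda'|\ell'$, adds a row $r=t_{\lambda'}|_{\mathcal E_V}$ and a column
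$$c=\big(\log\varpi_{\lambda'},(t_\lambda(\varpi_{\lambda'}))_{\lambda\in V_H}\big).$$
We claim that all $(r,c)$ in an open subgroup of $\Hom(\mathcal E_V,\BQ_p)\times(H_\fp^0\oplus\BQ_p^{V_H})$ occur. Given a small $c$, choose an idele $z$ of $H$ that is a $p^j$-th power of units at $\fp$ and $V_H$, has norm one to $K$ at $\fp$, and has logarithms $c$. Its Artin symbol is trivial on $H_\infty$. By Lemma \ref{kummer} for $H$, the inverse of this symbol has a lift with Kummer character $r$. Choose primes $\lambda'_i$ of degree one whose Frobenius elements approximate these lifts more and more closely. They form an auxiliary prime, and they have generators congruent to $z$ modulo $V_H$ and growing powers of $\fp$. This proves the claim. So the components $(r_\chi,c_\chi)_{\chi\in\wh G}$ can be chosen outside any proper Zariski closed set.

Let $A_\chi(y)$ be the matrix for $V$, and $R_\chi$ its determinant. The new determinant is
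$$R'_\chi=(y_{\ell'}+d_\chi)R_\chi-r_\chi\,\mathrm{adj}(A_\chi)\,c_\chi,$$
with constants $d_\chi$ that we do not control. If $A_\chi$ is singular, a generic row and column lower its corank by one, whatever $d_\chi$ is. If $R_\chi\ne0$, then $R'_\chi$ is non-constant. So after adding finitely many primes, all $R_\chi$ are non-constant.

Each $R_\chi$ has degree at most one in each variable. An irreducible factor involving $y_\ell$ therefore does not divide $\partial R_\chi/\partial y_\ell$, which is an entry of $\mathrm{adj}(A_\chi)$. So for generic $(r,c)$ the polynomial $r_\chi\mathrm{adj}(A_\chi)c_\chi$ is prime to $R_\chi$. Then $R'_\chi$ is linear and primitive in $y_{\ell'}$, hence irreducible. If two of the $R'_\chi$ were proportional, the corresponding non-constant functions $r_\chi\mathrm{adj}(A_\chi)c_\chi/R_\chi$ would differ by a constant. This is a proper closed condition, since the $r_\chi$ can be scaled independently.
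\end{proof}

\begin{prop}\label{factor}
There is $e=e_L\in\wh\BZ^\times$ with the following property. For all $H$, $S$ and $\chi\in\wh G$, there are $r\ge0$ and $c\ne0$ such that for every $V$
$$\theta_V(\chi_T;a)\equiv c\,T^rR_V(\chi^e;a)\pmod{T^{r+1}}.$$
Moreover $e_{L_1}=e_L$ whenever $L_1/L$ is abelian.
\end{prop}
\begin{proof}
Enlarging $S$ multiplies all $\theta_V(\chi_T;a)$ by the same non-zero series. So we may assume that $S$ is large for all fields between $L$ and $H$. Lemma \ref{product} for $L_1=H$, Theorem \ref{deriv}(b),(c) for $H$, and \eqref{regprod} give
$$\prod_\chi\theta_V(\chi_T;a)\equiv C\,T^{|S_H|-1}\prod_\chi R_V(\chi;a)\pmod{T^{|S_H|}},\qquad C\ne0.$$
Let $V$ be good. The leading coefficient in $T$ of each factor on the left is multilinear in $a$. So it is divisible by at most one of the irreducible polynomials on the right, as these share a variable. There are $|G|$ factors on each side. By unique factorization, the leading coefficient of $\theta_V(\chi_T;a)$ is $c\,R_V(\pi(\chi);a)$, for some $c\neq0$ and a unique permutation $\pi$ of $\wh G$.

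If $V\subset V'$ are good, put $a_\ell=\ord_\ell$ for $\ell\in V'\setminus V$. This shows that $\pi$, $c$ and the order $r$ are the same for $V$ and $V'$. By Lemma \ref{good} they are the same for all good sets, and the same substitution gives the congruence for all $V$, with $\pi(\chi)$ in place of $\chi^e$.

Using a set that is good for a larger field, we see that $\pi(\chi)$ does not depend on $H$. So $\pi=\pi_L$ permutes the finite order characters of $G_L$ and preserves every finite subgroup. Write $\pi(\chi)=\chi^{e(\chi)}$, with $e(\chi)$ a unit modulo the order of $\chi$. The regulators satisfy the product formula of Lemma \ref{product} up to a non-zero constant, by decomposition into eigenspaces. Unique factorization therefore gives
$$\pi_{L_1}(\chi|_{L_1})=\pi_L(\chi)|_{L_1}$$
for $L_1/L$ abelian. In particular $\pi(\chi\chi')\in\pi(\chi)\langle\chi'\rangle$. If $\langle\chi\rangle\cap\langle\chi'\rangle=1$, it follows that $e(\chi)\equiv e(\chi\chi')\equiv e(\chi')$ modulo the greatest common divisor of the orders. Any two characters are independent in this sense of a third one, of any prescribed order. So the $e(\chi)$ come from a single $e_L\in\wh\BZ^\times$. The last display, applied to characters independent of $L_1$, gives $e_{L_1}=e_L$.
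\end{proof}

We now interpolate the regulators over a branch $\rho=\chi_0[\,\cdot\,]$. Let $H$ be the field cut out by $\chi_0$, let $A$ be a matrix for $\cD_S(\rho)$, and let $B$ be the quotient of $\Lambda$ by a power of its maximal ideal. For almost all $i$, the local cohomology of $B(\rho^{-1}\chi_\cyc)$ at $\ell\in V$ is $L_\ell^\times\otimes B$ in degree $1$ and $B$ in degree $2$. Let $\cD^V$ be the fibre of the map $\cD_{S\cup V}(\rho)\otimes B\to B^V[-2]$ given by the local invariants. Each $a_\ell$ defines a map $\cD^V\to B[-1]$, and there is a localization triangle
$$\cD_S(\rho)\otimes B\longrightarrow\cD^V\xrightarrow{(\ord_\ell)}B^V[-1].$$
So $\cD^V$ is represented by a matrix $(A\ \ A_1)$, and $(t_\ell)$ by a matrix $(A_2\ \ A_3)$. The entries come from a compact ring, and we pass to the limit, letting $B$ grow slowly with $i$. With $x,y$ the diagonal matrices of the variables, put
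$$\Delta_V(\rho;a)=\det\begin{pmatrix}A&A_1\\ xA_2&xA_3+y\end{pmatrix}.$$

\begin{lem}\label{delta}
\begin{enumerate}
\item[(a)] Let $\chi$ be a finite order specialization of $\rho$ with $R_\emptyset(\chi)\ne0$ and $\chi_v\neq1$ for all $v\in S$. Then $f_S(\chi)\ne0$ and $\Delta_V(\chi;a)/f_S(\chi)=R_V(\chi;a)/R_\emptyset(\chi)$.
\item[(b)] If $\chi_0=1$ and $x_\ell,y_\ell\in\BZ_p$, then modulo $T^{|S|}$, and up to a unit,
$$\Delta_V((1+T)^\kappa;a)\equiv T^{|S|-1}\lim_i\Reg_{S\cup V}\big((\kappa_v)_{v\in S\setminus v_0},a\big).$$
\item[(c)] Let $P$ be a height one prime of $\Lambda$ such that $\rho_v\not\equiv1\bmod P$ for all $v\in S$. Then $\Delta_V(\rho;(t_\ell))\notin P$ for some $V$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Here the regulators are taken for a finite layer of $H_\infty$ through which $\chi$ factors. By Kummer theory, $H^1(\cD_S(\chi))\otimes\BQ$ is the kernel of $\log$ on the $\chi$-eigenspace of the units. It is zero, so $f_S(\chi)\ne0$. For $\ell'\in V$, let $\varepsilon_{\ell'}$ be the unique element of the $\chi$-eigenspace of the $V$-units with $\log\varepsilon_{\ell'}=0$, with valuation $1$ at $\lambda'$, and with valuation $0$ at the other chosen primes $\lambda$. Its denominators are bounded in $i$, so a fixed multiple of it gives a vector in the kernel of $(A\ \ A_1)$. By the Schur complement formula, both ratios equal $\lim\det(a_\ell(\varepsilon_{\ell'}))$.

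(b) Put $S'=S\cup V$, and let $Z_{S'}$ be the kernel of the sum $\BZ_p^{S'}\to\BZ_p$. Since $S$ is large, the $S'$-class group is trivial, and the $S'\fp$-units modulo $\Gamma_{S'}$ are identified with $L_\fp^\times/U$. Kummer theory and the invariants of the Brauer group therefore give
$$\cD_{S'}(1)\simeq[\Gamma_{S'}\otimes\BZ_p\longrightarrow U\oplus Z_{S'}],$$
where the map is the inclusion into $U$ and zero into $Z_{S'}$. So modulo $T$, the fibre of $a:\cD^V\to B^V[-1]$ is represented by the rows $p^{-2}\log$, the rows $a_\ell$, and zero rows indexed by $S\setminus v_0$. Lift this matrix. On the kernel of the other rows, the coefficient of $T$ in row $v$ is the Bockstein map followed by the local invariant at $v$. This is the local cup product with $\kappa$, which is $\pm\kappa_v$. The formula follows.

(c) The Pontryagin duals of $\coker A$ and $\coker A^t$ are the groups $H^1$ of $\cD_S^\vee(\rho)$ and of $\cD_S(\rho)$, taken with discrete coefficients. Evaluation of cocycles at $g\in G_{H_\infty}$ thus gives homomorphisms $c(g)\in\coker A$ and $r(g)\in\coker A^t$. If the Frobenius elements of $\ell_i$ tend to $g$ in $G_{L,S\fp}$, then $\ell$ is auxiliary. By local duality, its column in $A_1$ and its row in $A_2$ represent $c(g)$ and $r(g)$ up to sign.

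The classes that vanish on $G_{H_\infty}$ come from $H^1(H_\infty/L,\cdot)$ and from the local $H^0$ terms, at $S$ for $\cD_S^\vee$ and at $\fp$ for $\cD_S$. Each of these groups is killed by $\rho(g)-1$, respectively $\rho^{-1}\chi_\cyc(g)-1$, for any $g$ in the relevant Galois group. In each case one such element lies outside $P$. At $S$ this is the hypothesis. In the other cases the group has open image in $\Gal(K_\infty/K)$, so these elements generate an ideal of height at least two.

Hence the $c(g)$ and the $r(g)$ span the two cokernels over the residue field of $P$. These spaces have the same dimension. A group is not the union of two proper subgroups, so we can choose $g_1,g_2,\dots$ successively such that the $c(g_j)$ and the $r(g_j)$ both form bases. For the corresponding set $V$, the bordered matrix is invertible over the residue field, whatever $A_3$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{imc}]
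\emph{Step 1: divisibility up to the exponent.} Let $\rho$ be any branch and $e=e_L$. The character $\rho^e$ is a branch composed with an automorphism of $\Lambda$. The finite order specializations $\chi$ of $\rho$ with $\theta_S(\chi)\ne0$ and $\chi_v\ne1$ for $v\in S$ are Zariski dense. For these, Proposition \ref{factor} with $V=\emptyset$ gives $r=0$ and $R_\emptyset(\chi^e)\ne0$. By Lemma \ref{delta}(a), $f_S(\rho^e)\ne0$ and
\begin{equation}\label{ratio}
\theta_V(\rho;a)=q(\rho)\,\Delta_V(\rho^e;a),\qquad q(\rho):=\theta_S(\rho)/f_S(\rho^e).
\end{equation}
Since $1-\rho(v)$ and $1-\rho(v)^e$ generate the same ideal, $q(\rho)$ is independent of $S$ up to units.

Let $P$ have height one. Then $\rho_v\not\equiv1\bmod P$ for $v|p$, as in the last proof. The same holds for $v\nmid p$ ramified in $\chi_0$. Otherwise $P$ would contain $p$, and then $\mathrm{Frob}_v$ would be trivial on $K_\infty$, which is false. Also $\rho\bmod P$ has infinite image, so every ray class contains a prime with $\rho(v)\not\equiv1$. We can therefore choose $S$ to satisfy the hypothesis of Lemma \ref{delta}(c), for $\rho$ and hence for $\rho^e$. By \eqref{ratio}, $q(\rho)\in\Lambda_P$. Thus $q(\rho)\in\Lambda$.

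\emph{Step 2: equality.} Suppose $\chi_0=1$. Choose $V$ and $a$ such that \eqref{regprod} is non-zero, and specialize \eqref{ratio} at $(1+T)^\kappa$. By Theorem \ref{deriv}(b),(c) and Lemma \ref{delta}(b), the value of $q(\rho)$ at the trivial character is a unit. So $q(\rho)\in\Lambda^\times$. For general $\chi_0$, use \eqref{artin} and $e_H=e_L$. The product of the integral elements $q$ over the branches of all powers of $\chi_0$ is then the unit attached to the trivial branch of $H$. Hence
\begin{equation}\label{twisted}
\theta_S(\rho)\Lambda=f_S(\rho^e)\Lambda\quad\text{for every branch }\rho.
\end{equation}

\emph{Step 3: a common exponent.} Let $\tilde L/K$ be a Galois closure of $L$, and now put $e=e_{\tilde L}$. This is also the exponent of each subfield over which $\tilde L$ is cyclic. For any finite group, a positive multiple of the trivial character is an integral combination of permutation characters induced from cyclic subgroups. Apply \eqref{artin} and unique factorization in $\Lambda$, enlarging $S$ and then cancelling Euler factors. We find that \eqref{twisted} holds with this same $e$ for all fields between $K$ and $\tilde L$, in particular for $L$ and for $K$.

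\emph{Step 4: removing the exponent.} We work over $K$. Choose a quadratic Dirichlet character $\eta\neq1$, of conductor $d$ prime to $pd_K$, such that $\eta(p)=1$ and $S=\{\fp^*\}\cup\{v|d\}$ is large. Put
$$Z=\{t\in\wh\BZ:f_S(\eta\chi_\cyc^t)=0\}.$$
Then $0\in Z$, because $H^0(K_{\fp^*},\eta)$ injects into $H^1(\cD_S^\vee(\eta))$. The local cohomology at $v|d$ is torsion, so duality and complex conjugation $c$ show that $Z$ is stable under $t\mapsto1-t$.

On the branches containing these characters, $\theta_S(\rho)$ and $\theta_S(\chi_\cyc/\rho^c)$ differ by a non-zero constant and the value of $\rho$ at a fixed group element. This is Katz's functional equation; it follows from Theorem \ref{measure} with $k=1$ and the complex functional equation. So the zeros of $t\mapsto\theta_S(\eta\chi_\cyc^t)$ are also stable under $t\mapsto1-t$. By \eqref{twisted}, $Z$ is stable under $t\mapsto e-t$. Thus $Z$ contains all integer multiples of $e-1$.

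Suppose $\chi_\cyc^{e-1}\ne1$. Then $f_S(\eta\nu)=0$ for some Dirichlet character $\nu\ne1$ of $p$-power conductor. Indeed, if $\chi_\cyc^{e-1}$ has finite order, take it as $\nu$. Otherwise $f_S$ has infinitely many zeros on the cyclotomic line through $\eta$, and vanishes on it. But $\eta\nu$ is ramified at every $v\in S$, so $H^1(\cD_S(\eta\nu))\otimes\BQ$ is the kernel of the $\fp$-adic logarithm on an eigenspace of units in an abelian extension of $K$. This is zero by Brumer's theorem \cite{Br}, a contradiction.

So $e\equiv1$ modulo $(p-1)p^j$ for all $j$. For a branch as in the theorem, $\rho^e=\rho$, and \eqref{twisted} is the assertion.
\end{proof}

\section{Cyclotomic $p$-adic Formula}

Let $E/F$ and $p$ be as in Theorem \ref{main}. Put $M=FK$ and $n=[F:\BQ]$, and let $c$ generate $\Gal(M/F)$. Choose $E'/M$ isogenous to $E_M$, with endomorphism ring $\CO_K$. Then $T=T_pE'=T_\fp\oplus T_{\fp^*}$, and $G_M$ acts by $\varphi\oplus\varphi^c$, where $\varphi$ is $\BZ_p^\times$-valued of type $(1,0)$. We have $L(s,E/F)=L(s,\varphi)=L(s-1,\varphi^{-1})$.

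Let $\Sigma$ be a finite set of primes of $F$, containing the bad primes and those above $p$. Let $S$ consist of the primes of $M$ above $\Sigma$ and not above $\fp$, and assume $S$ is large. Put
$$\msl_E(s)=\theta_S(\varphi\langle\chi_\cyc\rangle^{1-s}),\qquad\Upsilon_E=u_1\Omega^{-n}\gamma(\varphi)\prod_{v\in\Sigma}L_v(1,E/F)^{-1}\ne0.$$
By Theorem \ref{measure}, $\msl_E(1)=\Upsilon_EL(1,E/F)$.

\begin{thm}\label{padic}
\begin{enumerate}
\item The corank of the $p^\infty$-Selmer group of $E/F$ is at most $\ord_{s=1}\msl_E(s)$.
\item Let $r$ be the rank of $E(F)$. If $\Sha(E/F)(p)$ is finite and $R_p(E/F)\ne0$, then $\ord_{s=1}\msl_E(s)=r$ and
$$\msl_E^{(r)}(1)/r!\sim\Upsilon_E\,|\Sha(E/F)(p)|\,R_p(E/F)\,\Omega(E/F).$$
\end{enumerate}
\end{thm}

We first compute the local terms at $p$. For $w|p$, let $T_w^+$ be $T_\fp$ if $w|\fp$, and $T_{\fp^*}$ if $w|\fp^*$. The group $H^1(M_w,T_w^+)$ has finite index in the $p$-adic completion $E'(M_w)^\wedge\subset H^1(M_w,T)$. Put
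$$t_w=[E'(M_w)^\wedge:H^1(M_w,T_w^+)]\cdot|H^2(M_w,T_w^+)|.$$
Let $\omega_w^\circ$ generate the differentials of a good model of $E'$ over a finite extension of $M_w$. Let $\vol^\circ$ be the measure $|\omega_w^\circ|_w$ on $E'(M_w)$ and on its Lie algebra, and let $D_w$ be the norm of the different of $M_w$.

\begin{lem}\label{local}
For $w|\fp$ we have $t_w\sim\vol^\circ(E'(M_w))\,D_w^{-1/2}\,\gamma(1,\varphi_w^\sm,\psi\circ\Tr)$. The same holds for $w|\fp^*$, with $\varphi^c$ in place of $\varphi$.
\end{lem}
\begin{proof}
The two cases are symmetric. Put $k=M_w$, with uniformizer $\varpi$ and residue cardinality $q$. Write $T_w^+=\BZ_p(\beta\chi_\cyc)$. The character $\beta$ has infinite order and is finite on inertia. Let $\ff$ be its conductor. The $\gamma$-factor in the statement is $\gamma(0,\beta,\psi\circ\Tr)\sim D_w^{1/2}g$. Here $g=q(1-\beta(\varpi))$ if $\beta$ is unramified, and otherwise $g$ is the Gauss sum of $\beta^{-1}$ on $(\CO_k/\ff)^\times$. So we must show that
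$$m(k,T_w^+):=\vol^\circ(H^1(k,T_w^+))/|H^2(k,T_w^+)|\sim g^{-1},$$
where volumes of $\BZ_p$-modules are taken through the logarithm, counting its finite kernel.

If $\beta$ is unramified, the reduction is good. Then $H^1$ is the group of points of the formal group, of volume $q^{-1}$, and $|H^2|\sim1-\beta(\varpi)$.

Suppose $\beta$ is ramified and $p$ is odd. Its order $d$ on inertia divides $p-1$, and $H^2=0$. The reduction is good over $k'=k(\varpi^{1/d})$, and $H^1$ is the group of Galois invariant points of the formal group over $\CO_{k'}$. Taking invariants is exact on the usual filtration. So the volume of $H^1$ is that of the invariants in $\fm_{k'}\mathrm{Lie}$, where $\mathrm{Lie}$ is the Lie algebra of the good model. Inertia acts by $\beta$ on the reduction of $\mathrm{Lie}$. The symbol of $u\in\CO_k^\times$ multiplies $\varpi^{1/d}$ by a root of unity congruent to $u^{-(q-1)/d}$. Hence the volume is $q^{-j/d}$, where $0<j<d$ and $\beta(u)\equiv u^{j(q-1)/d}$. All base $p$ digits of $j(q-1)/d$ equal $j(p-1)/d$, so Stickelberger's theorem gives $g\sim q^{j/d}$.

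Suppose $\beta$ is ramified and $p=2$. Then $\beta$ is quadratic on inertia, so $g\sim|\CO_k/\ff|^{1/2}$. There is a ramified extension $k'=k(\sqrt b)$, of discriminant $\ff$, such that the corresponding twist $E_1$ of $E'$ has good reduction. Its module $T_1^+$ fits into
$$0\to T_w^+\to\Ind_{k'}^kT_1^+\to T_1^+\to0,$$
and the Lie algebras form the sequence $0\to k\sqrt b\to k'\xrightarrow{\Tr}k\to0$. By the unramified case, $m(k',T_1^+)\sim m(k,T_1^+)$. By the long exact cohomology sequence, the quotient defining $m(k,T_w^+)$ would be a unit if we used the measure on $k\sqrt b$ induced by $\CO_{k'}$ and $\CO_k$. The lattice $\CO_k\frac12+\CO_k\sqrt b$ has discriminant $b$. So that measure gives $\CO_k\sqrt b$ the volume $|b|_w^{1/2}|\CO_k/\ff|^{1/2}$, while $\vol^\circ$ gives it $|b|_w^{1/2}$. Thus $m(k,T_w^+)\sim|\CO_k/\ff|^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{padic}]
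Let $\CS$ be the Selmer complex of $T$ over $M$, with local conditions $\RG(M_w,T_w^+)$ at $w|p$ and zero at the other primes above $\Sigma$. Its cyclotomic deformation is the sum of $\cD_S^\vee(\varphi\langle\chi_\cyc\rangle^{1-s})$ and the conjugate of this complex under $c$. By Theorem \ref{imc}, its determinant is $\msl_E(s)^2$ times an analytic function with unit values.

Let $\CS_f$ be the Selmer complex with local conditions $E'(M_v)^\wedge[-1]$. Its $H^2$ is the dual of the $p^\infty$-Selmer group, and its $H^3$ is the dual of $E'(M)[p^\infty]$. The local conditions agree rationally, so $\CS\otimes\BQ=\CS_f\otimes\BQ$. The Weil restriction of $E'$ to $F$ is isogenous to $E\times E$. The corank of a square matrix at $s=1$ is at most the order of vanishing of its determinant. This proves (1).

Under the hypotheses of (2), $H^1(\CS_f)=E'(M)\otimes\BZ_p$. The Bockstein map $H^1\to H^2$ of the cyclotomic deformation is, rationally and up to sign, the $p$-adic height pairing \cite[\S\S11.1--11.3]{Ne}. It is an isomorphism, so $\msl_E^2$ has order $2r$, and its leading coefficient is the Euler characteristic of $\CS$ relative to this isomorphism. For $\CS_f$ that Euler characteristic is $|\Sha(E'/M)(p)|R_p(E'/M)$. Changing the local conditions multiplies it by $t_w$ at $w|p$, and by $|E'(M_v)^\wedge|\sim\vol_\omega E'(M_v)$ at the other $v$ above $\Sigma$. Here $\omega$ is a differential on $E'/M$, and $\vol_\omega E'(M_v)=c_v|\omega/\omega_v|_vL_v(1,E'/M)^{-1}$ for all finite $v$. By Lemma \ref{local},
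\begin{equation}\label{lead}
\Big(\frac{\msl_E^{(r)}(1)}{r!}\Big)^2\sim|\Sha(E'/M)(p)|\,R_p(E'/M)\,\frac{\gamma(\varphi)^2}{|d_M|^{1/2}}\prod_{v\mid\Sigma}\vol_\omega E'(M_v)\prod_{w|p}|\omega/\omega_w^\circ|_w^{-1}.
\end{equation}

For each of the $2n$ embeddings $\tau:M\to\BC$, write the period lattice of $\omega^\tau$ as $\Omega_\tau\fa_\tau$, with $\fa_\tau$ an ideal of $\CO_K$ prime to $p$ and $\Omega_{\bar\tau}=\ov{\Omega}_\tau$. Since $p\nmid d_K$, the product of the archimedean volumes is $\sim\prod_\tau\Omega_\tau$. There is an isogeny of degree prime to $p$ from $E'^\tau$ to $E_0$. So $\Omega_\tau/\Omega$ has the same valuation as the ratio of $\omega^\tau$ to a good differential. Therefore
$$\prod_{w|p}|\omega/\omega_w^\circ|_w^{-1}\sim\Omega^{-2n}\prod_{v|\infty}\vol_\omega E'(M_v),$$
and the right side of \eqref{lead} is $\sim\Upsilon_E^2\,|\Sha(E'/M)(p)|\,R_p(E'/M)\,\Omega(E'/M)$.

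Up to $p$-adic units, the product $|\Sha(p)|R_\infty\Omega$ is invariant under Weil restriction and isogeny \cite{Mi1}, \cite[I.7]{Mi2}. So its value for $E'/M$ is the square of its value for $E/F$. Also $R_p/R_\infty$ for $E'/M$ is the square of that for $E/F$, because $E(M)_\BQ=E(F)_\BQ\oplus\sqrt{d_K}E(F)_\BQ$ is an orthogonal sum for both pairings. Taking square roots proves (2).
\end{proof}

\section{Complex and $p$-adic Gross--Zagier Formulae}

\begin{thm}\label{GZ}
Assume that $E/F$ has root number $-1$. If $L'(1,E/F)=0$, then $\msl_E'(1)=0$. Otherwise there is a point $P_0\in E(F)$ of infinite order such that
$$\msl_E'(1)=\pm\Upsilon_E\,L'(1,E/F)\,\frac{(P_0,P_0)_p}{(P_0,P_0)_\infty}.$$
\end{thm}

As in the proof of Theorem \ref{twists}, choose a quadratic character $\eta$ of $G_F$ with $L(1,E^\eta/F)\ne0$. We may enlarge $\Sigma$ to contain its ramified primes. By Theorem \ref{padic}(1), $E^\eta(F)$ is finite, and hence so is $E^\eta(M)$. A subscript $M$ denotes base change to $M$. By Tate's theorem on lifting projective representations, applied to the Klein four group cut out by $M$ and $\eta$, there is a finite order character $\chi$ of $G_M$ with $\chi^c/\chi=\eta_M$.

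Let $\sigma$ be the automorphic induction of $\varphi\chi^{-1}$ to $F$. It is cuspidal of parallel weight two, with central character $\chi^{-1}|_{\mathbb A_F^\times}$. For every finite order character $\nu$ of $G_F$,
\begin{equation}\label{RS}
L(s-\tfrac12,\sigma_M\otimes\chi\nu_M)=L(s,E\otimes\nu)\,L(s,E^\eta\otimes\nu).
\end{equation}
For $\nu=1$ the sign is $-1$. The local root numbers therefore determine a tower of Shimura curves over $F$, with Jacobians $J$, and a transfer $\pi$ of $\sigma$ that occurs in it. Let $A$ be the corresponding simple factor of $J$. Over $\ov F$ it is isogenous to a power of $E$.

Every $v|p$ splits in $M$, say as $ww^c$ with $w|\fp$. The variety $A$ is potentially good ordinary at $v$, with unit character $\alpha_v=(\varphi\chi^{-1})_{w^c}$. For $\nu$ a finite order character of the cyclotomic $\BZ_p$-extension, put
$$Z(\nu)=\prod_{v|p}\prod_{w|v}\frac{\gamma\big(0,(\alpha_v\chi_w\nu_v)^{-1},\psi\circ\Tr\big)}{L_w(\frac12,\sigma_M\otimes\chi\nu_M)}.$$
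By the Weil bounds $Z(1)\neq0$, so we are not in the exceptional case of \cite{D2}.

\begin{thm}[Yuan--Zhang--Zhang, Disegni]\label{cited}
There are a constant $C\ne0$ and a cyclotomic $p$-adic $L$-function with
$$\msl_{\sigma,\chi}(\nu)=C\,Z(\nu)\,L(\tfrac12,\sigma_M\otimes\chi\nu_M).$$
There are Heegner points $P\in A(M^\ab)\otimes\ov\BQ$ for $(\pi,\chi)$ and $P^\vee\in A^\vee(M^\ab)\otimes\ov\BQ$ for $(\pi^\vee,\chi^{-1})$, and a number $Q\neq0$, such that
$$(P,P^\vee)_\infty=Q\,C\,L'(\tfrac12,\sigma_M\otimes\chi),\qquad(P,P^\vee)_p=\pm\frac{Q}{Z(1)}\,\frac d{ds}\msl_{\sigma,\chi}(\langle\chi_\cyc\rangle^s)\Big|_{s=0}.$$
Moreover $P=0$ if the complex derivative vanishes.
\end{thm}

This is \cite[Theorem 1.2]{YZZ} together with \cite[Theorems A and B]{D2}, for test vectors with non-zero toric integral. We use the latter with the correction by a factor $2$ given in \cite[Appendix B]{D3}. A change of additive character only multiplies $Z$ and $\msl_{\sigma,\chi}$ by a constant and a group element.

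We do not yet know that $E(F)$ has rank one. The next lemma replaces this information.

\begin{lem}\label{line}
If $P\ne0$, there are $P_0\in E(F)$ of infinite order and $b\in\ov\BQ$ such that $(P,P^\vee)_*=b\,(P_0,P_0)_*$ for both $*=\infty$ and $*=p$.
\end{lem}
\begin{proof}
Put $\CM=\varinjlim\Hom_{\ov F}(J,E)\otimes_\BZ\ov\BQ$. Through the Hodge class, its elements are functions on the tower of curves. Fix a CM point $z$ for $M$. Let $W(\pi,\chi)\subset E(\ov F)\otimes\ov\BQ$ be spanned by the integrals
$$\int_{\Gal(M^\ab/M)}f(z^g)\chi(g)\,dg,\qquad f\in\CM[\pi].$$
It is stable under $K$. It does not depend on $z$, since the CM points for $M$ form one Hecke orbit.

We have $\CM[\pi]=\pi\otimes\big(\Hom^0_{\ov F}(A,E)\otimes_{\mathrm{End}^0A}\ov\BQ\big)$. Comparing Tate modules shows that the second factor is a sum of two lines, on which $G_M$ acts by $\chi$ and $\chi^c$. The corresponding integrals lie in $E(M)\otimes\ov\BQ$ and in $E^\eta(M)\otimes\ov\BQ=0$. By Shimura reciprocity the integral is a toric functional on $\pi$, and such functionals have multiplicity at most one (Tunnell--Saito; see \cite[Chapter 1]{YZZ}). So $W(\pi,\chi)\subset E(M)\otimes\ov\BQ$ has dimension at most one.

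The curves, the Hecke action and $E$ are defined over $F$. Hence $c\,W(\pi,\chi)=W(\pi,\chi^c)$. Multiplying $f$ by the locally constant function $\nu\circ\det$ on the set of geometric components shows that $W(\pi\otimes\nu^{-1},\chi\nu_M)=W(\pi,\chi)$ for every finite order $\nu$. Now let $\tau\in G_\BQ$ act on the coefficients. The character $\chi^\tau/\chi$ is $c$-invariant, so it equals some $\nu_M$. Thus
$$(\pi^\tau,\chi^\tau)=\begin{cases}(\pi\otimes\nu^{-1},\ \chi\nu_M)&\text{if $\tau$ fixes $K$},\\ (\pi\otimes(\nu\eta)^{-1},\ \chi^c(\nu\eta)_M)&\text{otherwise}.\end{cases}$$
So $W(\pi,\chi)+W(\pi,\chi^c)$ is stable under all $\tau$, and it contains $W(\pi^\vee,\chi^{-1})$. It descends to a subspace of $E(M)\otimes\BQ$ of dimension at most two, stable under $K$ and $c$. As $P\neq0$, this subspace is $KP_0$ for some $P_0\in E(F)$ of infinite order.

Write the identity of $A_{\ov F}$ as a rational combination of composites $A\to E\to A$. By functoriality of heights, $(P,P^\vee)_*$ is a $\ov\BQ$-linear combination of terms $(\alpha P_0,P_0)_*$ with $\alpha\in K$, and the coefficients do not depend on $*$. Finally $(\alpha P_0,P_0)_*=\frac12\Tr_{K/\BQ}(\alpha)(P_0,P_0)_*$.
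\end{proof}

\begin{proof}[Proof of Theorem \ref{GZ}]
For $v=ww^c$ as above, $(\alpha_v\chi_{w^c})^{-1}=\varphi_w^\sm|\cdot|$ and $(\alpha_v\chi_w)^{-1}=\eta_v\varphi_w^\sm|\cdot|$. So the product of the $\gamma$-factors in $Z(\nu)$ is $\gamma(\varphi\nu_M^{-1})\gamma(\varphi\eta_M\nu_M^{-1})$. By Theorem \ref{measure} and \eqref{RS},
$$\theta_S(\varphi\nu_M^{-1})\,\theta_S(\varphi\eta_M\nu_M^{-1})=\frac{u_1^2}{C\,\Omega^{2n}}\,\msl_{\sigma,\chi}(\nu)\prod_{v\in\Sigma,\ v\nmid p}L_v(\tfrac12,\sigma_M\otimes\chi\nu_M)^{-1}.$$
This holds for finite order $\nu$, hence identically on the cyclotomic line. Differentiating at $\nu=1$ and using Theorem \ref{cited} gives
$$\msl_E'(1)\,\msl_{E^\eta}(1)=\pm\Upsilon_E\Upsilon_{E^\eta}\,\frac{(P,P^\vee)_p}{QC}.$$
Here $\msl_{E^\eta}(1)=\Upsilon_{E^\eta}L(1,E^\eta/F)\ne0$. If $L'(1,E/F)=0$, then $P=0$ and $\msl_E'(1)=0$. Otherwise $(P,P^\vee)_\infty=QC\,L'(1,E/F)L(1,E^\eta/F)\neq0$. Eliminate $QC$ and apply Lemma \ref{line}.
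\end{proof}

\section{Proof of Main Theorem \ref{main}}

Bertrand's theorem \cite{Be} states that on a CM elliptic curve over a number field, the $\fp$-adic height of a point of infinite order is non-zero. Here the $\fp$-adic height is the one attached to $\kappa$. (See also \cite[Theorem A.1]{AH}, and \cite{D1} for its use over totally real fields.) The character $\log\chi_\cyc$ is a non-zero multiple of $\kappa+\kappa^c$, and the heights for $\kappa$ and $\kappa^c$ agree on points fixed by $c$. Hence
\begin{equation}\label{bertrand}
(P_0,P_0)_p\ne0\quad\text{for every }P_0\in E(F)\text{ of infinite order}.
\end{equation}

Assume $\ord_{s=1}L(s,E/F)=1$. By Theorem \ref{GZ} and \eqref{bertrand}, $E(F)$ is infinite and $\msl_E$ has a simple zero. By Theorem \ref{padic}(1), $E(F)$ has rank one and $\Sha(E/F)(p)$ is finite. Theorems \ref{GZ} and \ref{padic}(2) now give
$$\Upsilon_E\,L'(1,E/F)\,\frac{R_p(E/F)}{R_\infty(E/F)}\ \sim\ \msl_E'(1)\ \sim\ \Upsilon_E\,|\Sha(E/F)(p)|\,R_p(E/F)\,\Omega(E/F).$$
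Cancelling $\Upsilon_ER_p(E/F)\ne0$, we obtain $\Sha_\an(E/F)\sim|\Sha(E/F)(p)|$. This holds for every isomorphism $\BC\cong\BC_p$. The valuation of a transcendental number varies with the isomorphism, so $\Sha_\an(E/F)$ is algebraic. This proves (i).

Now assume that $E(F)$ has rank one and $\Sha(E/F)(p)$ is finite. By \eqref{bertrand} and Theorem \ref{padic}(2), $\msl_E$ has a simple zero at $s=1$. Restore to $\msl_E$ the Euler factors at the primes of $\Sigma$ not above $p$; they are finite and non-zero at $s=1$. By Theorem \ref{measure} and the complex functional equation, the resulting function satisfies
$$\msl(s)=\epsilon(E/F)\,\langle\chi_\cyc(g)\rangle^{s-1}\msl(2-s)$$
for some $g\in G_F$. So the root number $\epsilon(E/F)$ is $-1$. Theorem \ref{GZ} then gives $L'(1,E/F)\ne0$, which proves (ii). \qed

\end{document}
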